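\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\spt}{spt}

\title{Homological competitors and the product problem for Almgren-minimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, in every dimension $d\neq2$ and every codimension, a set is Almgren minimal exactly when it minimizes area among its homological competitors. We use this to construct two Almgren-minimal cones whose product is not Almgren minimal, which answers a question of David. It also follows that products with Euclidean spaces preserve minimality when $d\ne2$, and that entire Almgren-minimal sets of codimension one are Mumford--Shah minimal. For $d=2$, the product with a line can fail to be minimal in a convex domain.
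\end{abstract}
\maketitle

\section{Introduction}

A closed set is Almgren minimal if no compactly supported Lipschitz deformation lowers its Hausdorff measure \cite{Alm}. The singularities of such sets are modeled on minimal cones. These are classified for surfaces in $\R^3$ \cite{Tay}, but in higher dimensions even examples are hard to obtain.

Products are the obvious source of candidates. David asked whether the orthogonal product of two Almgren-minimal sets is always Almgren minimal \cite[Remark 8.22]{Dav}; the question is restated in \cite{Lia13,Lia14b,HLZ}. It has been open even when one factor is a line \cite[Section 5.3]{Lia14b}, because a slice of a deformation of $E\times\R$ need not be a deformation of $E$. All that a slice retains is homological information.

Here we show that this information suffices when $d\neq2$. Roughly speaking, a \emph{homological competitor} of $E$ is a set which fills every boundary cycle that $E$ fills, whatever the coefficient group; see Definition~\ref{def:hom}. We call $E$ \emph{homologically minimal} if no such competitor has smaller measure.

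\begin{theorem}\label{thm:main}
Let $1\le d<n$ with $d\ne2$, let $U\subset\R^n$ be open and convex, and let $E\subset U$ be relatively closed with locally finite $\cH^d$ measure. Then $E$ is Almgren minimal in $U$ if and only if it is homologically minimal in $U$.
\end{theorem}

No regularity is required of $E$ or of its competitors.

\subsubsection*{Products of minimal cones.}
By Theorem~\ref{thm:main}, a piece of a set whose top-dimensional relative cohomology vanishes can be removed at almost no cost. This cohomology is multiplicative under products, and $\Z_2\otimes\Z_3=0$. We construct minimal cones for which it equals $\Z_2$ and $\Z_3\oplus\Z_3$, and so answer David's question in the negative.

\begin{theorem}\label{thm:cones}
For every sufficiently large $d$ there are $d$-dimensional Almgren-minimal cones $E_2,E_3\subset\R^{d+4}$ such that $E_2\times E_3$ is not Almgren minimal in $\R^{2d+8}$.
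\end{theorem}

\subsubsection*{Cylinders and Mumford--Shah minimal sets.}
For a Euclidean factor the answer is positive.

\begin{theorem}\label{thm:cyl}
Let $E$ be a $d$-dimensional Almgren-minimal set in a convex open set $U\subset\R^n$, with $d\ne2$. Then $E\times\R^k$ is Almgren minimal in $U\times\R^k$ for every $k\ge1$.
\end{theorem}

A closed set $F\subset\R^n$ is a \emph{Mumford--Shah competitor} of $E$ if $F=E$ outside a closed ball $B$, and $F$ separates any two points of $\R^n\setminus(B\cup E)$ that $E$ separates. Sets minimizing $\cH^{n-1}$ among these competitors are Almgren minimal. The converse is raised as a question in the introduction of \cite{Lia13}. For $n=3$ it follows from the recent classification of entire minimizers by Caselli and Lihn \cite{CL}. We obtain all higher dimensions.

\begin{corollary}\label{cor:MS}
For $n\ge4$, every $(n-1)$-dimensional Almgren-minimal set in $\R^n$ is Mumford--Shah minimal.
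\end{corollary}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:cyl} are both false for $d=2$, as Theorem~A in the Appendix shows. The domain in that example is bounded. We do not decide whether they hold for \emph{entire} two-dimensional sets in $\R^n$, $n\ge4$.
\end{remark}

\subsubsection*{Earlier work on products.}
The results known so far are positive, and assume more than Almgren minimality of the factors. Liang proved that her topological minimal sets remain minimal after multiplication by $\R^k$ \cite[Proposition 3.23]{Lia13}, and that $Y\times Y$ is minimal \cite{Lia14a}. She also treated the product of a paired calibrated set with a calibrated set of codimension one \cite{Lia24}. Most recently, Huang, Liang and Zhang \cite{HLZ} proved minimality for the product of any two of the regular simplex cones of Lawlor and Morgan.

\subsection{Outline of the proof}
The starting point is the idea behind \cite[Proposition 3.2]{CL}. There, a deformation is obtained without any geometric description of it: the target is an annulus, hence a $K(\Z,1)$, and a homology computation produces the map. An arbitrary competitor $F$ is far from being an Eilenberg--MacLane space. However, we may thicken $F$ and add a $(d-1)$-dimensional skeleton, which has no area. When $d\ge3$ the result agrees with a $K(G,d-1)$ up to dimension $d$, and this is all that a map from a $d$-dimensional set can detect. Collapsing the thickening then proves Theorem~\ref{thm:main}. For the area of maps from manifolds, counted with multiplicity, the reduction of homotopy to homology in dimensions $d\ge3$ is due to White \cite{Whi84}.

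The torsion mechanism in Theorem~\ref{thm:cones} is the one in Pontryagin's two surfaces with three-dimensional product \cite{Pon}. The task is to realize it with minimal cones. We start from two stationary complexes in $\Sp^5$: the Veronese surface, and three triple M\"obius bands with a common boundary. We then prove that the cone over the product of either one with a sphere of large dimension is minimal. For smooth links and area-minimizing currents, this stabilization was proved by Zhang \cite{Zha} using Lawlor's criterion \cite{Lawlor}. Our second link has triple junctions, and we treat it by slicing down to a Steiner problem, in the spirit of \cite{LM}.

\section{Preliminaries}

Throughout, $U\subset\R^n$ is open and convex, and $E\subset U$ is relatively closed with locally finite $\cH^d$ measure. A \emph{body} is a compact convex set $D\subset U$ with nonempty interior. We write $H^i(\,\cdot\,;G)$ for \v Cech cohomology and omit $G$ when $G=\Z$. Recall its continuity property: a class on a compact set extends to a neighborhood, and a class that vanishes on a compact set vanishes on a neighborhood of it.

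\begin{definition}
A \emph{deformation in $D$} is a Lipschitz map $\varphi:\R^n\to\R^n$ with $\varphi=\id$ outside $\inte D$ and $\varphi(D)\subset D$. The set $E$ is \emph{Almgren minimal} if $\cH^d(E\cap D)\le\cH^d(\varphi(E\cap D))$ for every body $D$ and every deformation $\varphi$ in $D$.
\end{definition}

Since $U$ is convex, this agrees with the usual definitions. Almgren-minimal sets are rectifiable \cite{Alm,DS}.

\begin{definition}\label{def:hom}
Given a body $D$, put $(X,A)=(E\cap D,E\cap\partial D)$. A compact set $F\subset\R^n$ containing $A$ is a \emph{homological competitor} of $(X,A)$ if, for every finitely generated abelian group $G$, each class in $H^{d-1}(A;G)$ that extends to $F$ also extends to $X$. The set $E$ is \emph{homologically minimal} if $\cH^d(X)\le\cH^d(F)$ for all such $D$ and $F$.
\end{definition}

\begin{remark}
For a single $G$, this is a cohomological form of Reifenberg's spanning condition \cite{Rei}, as used in \cite{HP}. We impose it for all $G$ at once, so our notion is not that of \cite{Lia13}.
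\end{remark}

\subsubsection*{Classes concentrated near a fiber.}
Let $Z$ be metrizable, and let $f$ be a continuous map from an open subset of $Z$ to an oriented $j$-manifold. Let $I$ be a closed coordinate ball such that $f^{-1}(I)$ is closed in $Z$, and let $[I]$ generate $H^j(I,\partial I)$. For $c\in H^i(f^{-1}(I);G)$, excision turns $c\smile f^*[I]$ into a class
\[
c\star f\in H^{i+j}\big(Z,Z\setminus f^{-1}(\inte I);G\big).
\]
We also regard it as a class on $(Z,A)$, for any closed and possibly empty set $A$ disjoint from $f^{-1}(I)$. It commutes with restriction to closed subsets and does not change when $I$ shrinks. Thus, by continuity, for compact $S\supset A$ and $v\in\inte I$,
\begin{equation}\label{eq:slice}
c\star f\ne0\text{ on }(S,A)\quad\Longrightarrow\quad c\neq0\text{ on }S\cap f^{-1}(v).
\end{equation}

\subsubsection*{The two links.}
Let $L_2\subset\Sp^4\subset\Sp^5$ be the Veronese surface. It is a minimally embedded real projective plane, so $H^2(L_2)=\Z_2$.

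Next, let $v_1,v_2,v_3\in\R^2\subset\C^2$ be unit vectors with sum zero, and set
\[
L_3=\bigcup_{j=1}^3\big\{(\cos s\,e^{it},\ \sin s\,e^{3it}v_j):0\le s\le\tfrac\pi2,\ t\in\R\big\}\subset\Sp^5\subset\C\times\C^2.
\]
This is a disjoint union of four circles and three open annuli, which we call sheets. Each sheet is part of one of Lawson's ruled minimal surfaces \cite{Lawson} in a great $3$-sphere. All three sheets are attached with degree one to the circle $\{s=0\}$, and each is attached with degree three to its own circle $\{s=\pi/2\}$. If $a_j$ is the class dual to a point of the $j$-th sheet, the exact sequence of $L_3$ relative to the four circles gives
\begin{equation}\label{eq:L3}
H^2(L_3)=\langle a_1,a_2,a_3\mid a_1+a_2+a_3=0,\ 3a_j=0\rangle\cong\Z_3\oplus\Z_3 .
\end{equation}
In particular, no $a_j$ vanishes.

\section{Proof of Theorem~\ref{thm:main}}

We first show that a thin neighborhood of a compact set can be collapsed at little cost. Related approximations appear in \cite{Feu}, and the averaging over grids is modeled on \cite{Whi99}.

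\begin{lemma}\label{lem:collapse}
Let $D'$ be a body, let $S\subset D'$ be compact with $\cH^d(S)<\infty$, and let $F\subset S\cap\inte D'$ be compact. For every $\varepsilon>0$ there are an open set $V$ with $F\subset V\subset D'$ and a deformation $\psi$ in $D'$ such that
\[
\cH^d(\psi(S\cup V))\le\cH^d(S)+\varepsilon .
\]
\end{lemma}

\begin{proof}
Fix $0<\eta<1/8$. Constants $C$ depend only on $n$ and $\cH^d(S)$.

\emph{Flattening the rectifiable part.} At almost every point of the rectifiable part of $F$, the blow-ups of $\cH^d|_S$ converge to the area measure of a plane. Center coordinates at such a point, with $x'$ tangent and $x''$ normal to this plane. Consider the slab and the disk
\[
\Sigma=\{|x'|<(1-4\eta)r,\ |x''|<\eta r\},\qquad \Delta=\overline\Sigma\cap\{x''=0\}.
\]
For all small $r$ we have
\[
\cH^d(S\cap\overline B_r\setminus\Sigma)\le C\eta r^d,\qquad \cH^d(\Delta)\le\cH^d(S\cap B_r).
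\]
By Vitali's theorem, finitely many disjoint such balls in $\inte D'$ cover the rectifiable part of $F$ up to measure $\eta$. Their radii satisfy $\sum r_i^d\le C$.

In each ball let $\psi_1(x)=(x',(1-\zeta(x))x'')$. Here $0\le\zeta\le1$ is $C/(\eta r)$-Lipschitz, equals $1$ on $\Sigma$, and is supported in $\{|x'|\le(1-3\eta)r,\ |x''|\le2\eta r\}$. Let $\psi_1=\id$ elsewhere. Then $\psi_1$ is a $C$-Lipschitz deformation sending each slab $\Sigma_i$ into its disk $\Delta_i$. Define the compact sets
\[
S_1=\psi_1(S)\cup\bigcup_i\Delta_i,\qquad R=\psi_1\Big(F\setminus\bigcup_i\Sigma_i\Big)\subset S_1\cap\inte D'.
\]
By the estimates above, $\cH^d(S_1)\le\cH^d(S)+C\eta$, and the rectifiable part of $R$ has measure at most $C\eta$.

\emph{Pushing the remainder into a grid.} Choose a smooth $\chi:\R^n\to[0,1]$, supported in $\inte D'$ and equal to $1$ near $R$, such that $T=S_1\cap\spt\chi\setminus R$ has $\cH^d(T)<\eta$. Fix $\ell>0$ with $\ell|\nabla\chi|\le1$ and $\sqrt n\,\ell<\dist(\spt\chi,\partial D')$. By the Besicovitch--Federer projection theorem, we may rotate the axes so that the purely unrectifiable part of $R$ has null projection on every coordinate $d$-plane.

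For $0<\beta<\ell/2$, let $\sigma:\R\to\R$ be smooth and nondecreasing, with $\sigma(t+\ell)=\sigma(t)+\ell$ and $\sigma=\ell/2$ on $[\beta,\ell-\beta]$. For $a$ uniformly distributed in $[0,\ell)^n$, put
\[
g(x)=\big(a_i+\sigma(x_i-a_i)\big)_{i=1}^n,\qquad \psi_2=\id+\chi\,(g-\id).
\]
Since $|g_i(x)-x_i|\le\ell$, the map $\psi_2$ is a deformation in $D'$, and its $i$-th component has gradient at most $C(1+\sigma'(x_i-a_i))$. So the image of a sufficiently small cube at $x$ is covered by $C\prod_i(1+\sigma'(x_i-a_i))$ cubes of the same size. It follows that
\begin{equation}\label{eq:transition}
\cH^d(\psi_2(T))\le C\int_T\prod_{i=1}^n\big(1+\sigma'(x_i-a_i)\big)\,d\cH^d(x).
\end{equation}
As $\sigma'$ has mean one, the right side has expectation at most $C\eta$, whatever $\beta$ is.

Call $x\in R$ a \emph{crossing} if $x_i\in a_i+\ell\Z$ for $d$ indices $i$, and let $\nu(a)$ be the number of crossings. By the area formula and the choice of axes, $\ell^d\nu(a)$ has expectation at most $C\eta$. Almost surely no point of $R$ has $d+1$ such indices, because $\cH^{d+1}(R)=0$.

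Let $V_\beta$ be the open $\beta$-neighborhood of $R$. For almost every $a$, compactness gives the following once $\beta$ is small. Any $x\in V_\beta$ with $\dist(x_i,a_i+\ell\Z)\le\beta$ for $d$ indices is close to a crossing, and $g(x)$ lies in a $d$-cube of side $\ell$ determined by that crossing. The other points of $V_\beta$ are sent into the $(d-1)$-skeleton of a grid. Hence $\cH^d(g(V_\beta))\le\ell^d\nu(a)$.

We can therefore fix $\beta$ so that $\chi=1$ on $V_\beta$, and $\cH^d(g(V_\beta))\le C\eta$ with probability greater than $1/2$. By \eqref{eq:transition}, one such $a$ also satisfies $\cH^d(\psi_2(T))\le C\eta$. Set $\psi=\psi_2\circ\psi_1$ and $V=\psi_1^{-1}(V_\beta)\cup\bigcup_i\Sigma_i$. Then $F\subset V$ and
\[
\psi(S\cup V)\subset(S_1\setminus\spt\chi)\cup\psi_2(T)\cup g(V_\beta).
\]
The right side has measure at most $\cH^d(S)+C\eta$.
\end{proof}

The next proposition is the general form of the construction in \cite{CL}. It is the only place where $d\ne2$ is used.

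\begin{proposition}\label{prop:key}
Let $d\ne2$, let $D\subset\inte D'$ be bodies, and put $(X,A)=(E\cap D,E\cap\partial D)$. Let $F\subset D$ be a homological competitor and $V$ a neighborhood of $F$. Then there is a Lipschitz map $f:\R^n\to\R^n$ with
\[
f=\id\text{ outside }\inte D,\qquad f(D)\subset D',\qquad\cH^d(f(X)\setminus V)=0 .
\]
\end{proposition}

\begin{proof}
Take a convex polytope $\Pi\subset D'$ with $D\subset\inte\Pi$. Triangulate it so finely that the union $P$ of the closed $n$-simplices meeting $F$ lies in $V$. Note that $F\subset\inte P$. Let $Y$ be the union of $P$ and the $(d-1)$-skeleton of $\Pi$, so that $\cH^d(Y\setminus V)=0$. We claim that the inclusion $A\to Y$ extends to a continuous map $f_0:X\to Y$.

\emph{Removing cells.} It is enough to extend it to a map into a CW complex $\mathcal K$ obtained from $Y$ by attaching cells of dimension at least $d+1$. Indeed, the image of such a map lies in a finite subcomplex. Since $\cH^{d+1}(X)=0$, the topological dimension of $X$ is at most $d$ \cite[Chapter VII]{HW}. Hence maps from closed subsets of $X$ to $\Sp^j$, $j\ge d$, extend over $X$ \cite[Theorem VI 4]{HW}. Applying this to the boundary of a small ball in an attached cell of highest dimension, we make the map miss a point of that cell. We then push it radially off the cell. After finitely many steps the image is in $Y$, and nothing has changed on $A$.

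\emph{The case $d\ge3$.} The complex $Y$ has the same $(d-1)$-skeleton as $\Pi$, so it is $(d-2)$-connected. By the Hurewicz theorem, $G=\pi_{d-1}(Y)\cong H_{d-1}(Y)$ is a finitely generated abelian group. Killing the higher homotopy groups of $Y$ with cells of dimension at least $d+1$ gives a complex $\mathcal K$ of type $K(G,d-1)$. For compact $Z$, homotopy classes of maps $Z\to\mathcal K$ correspond naturally to elements of $H^{d-1}(Z;G)$ \cite{Hub}.

The class of the inclusion $A\to\mathcal K$ extends to $F$, because $F\subset Y$. By Definition~\ref{def:hom} it extends to $X$. So the inclusion is homotopic to a map that extends over $X$, and by Borsuk's homotopy extension theorem it extends as well.

\emph{The case $d=1$.} Number the components $Y_j$ of $Y$. The index $j$ defines a class in $H^0(F)$, whose restriction to $A$ extends to $X$. Hence $X$ splits into disjoint compact sets $X_j$ with $A\cap X_j\subset Y_j$. Make each $Y_j$ contractible by attaching cells of dimension at least two, and extend over each $X_j$. This proves the claim.

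\emph{Making the map Lipschitz.} Let $r$ be a Lipschitz retraction of a neighborhood of the polyhedron $Y$ onto $Y$. Since $f_0-\id$ vanishes on $X\cap\partial D$, it is a uniform limit on $X$ of maps in $C_c^\infty(\inte D;\R^n)$. So there is a smooth $f_1$, equal to the identity outside a compact subset of $\inte D$, such that $r\circ f_1$ is defined on $X$. As $A\subset\inte P$, the map $r\circ f_1$ fixes all points of $X$ near $\partial D$. It therefore stays Lipschitz when extended by the identity on $\partial D$. Extend it to a Lipschitz map on $D$, compose with the nearest-point projection onto $\Pi$, and use the identity outside $D$. The resulting map $f$ sends $X$ into $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ be a body and $(X,A)=(E\cap D,E\cap\partial D)$. If $\varphi$ is a deformation in $D$, pulling back classes by $\varphi$ shows that $\varphi(X)$ is a homological competitor. So homological minimality implies Almgren minimality, for every $d$.

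Conversely, let $E$ be Almgren minimal and let $F$ be a homological competitor of finite measure. The nearest-point projection of $F$ onto $D$ is again a competitor, by pullback, and its measure is no larger. So we may assume $F\subset D$. Choose a body $D'$ with $D\subset\inte D'$. The set $S=F\cup(E\cap D'\setminus D)$ is compact because $A\subset F$. Take $V,\psi$ from Lemma~\ref{lem:collapse}, and then $f$ from Proposition~\ref{prop:key}. Up to a null set, $f(E\cap D')\subset S\cup V$. Testing minimality with $\psi\circ f$ gives
\[
\cH^d(E\cap D')\le\cH^d(\psi(S\cup V))\le\cH^d(F)+\cH^d(E\cap D'\setminus D)+\varepsilon .
\]
Since $\varepsilon$ is arbitrary, $\cH^d(X)\le\cH^d(F)$.
\end{proof}

For cylinders we can now slice, as in \cite[Proposition 3.23]{Lia13}.

\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
It suffices to consider a deformation $\varphi$ in $D\times B$, where $D$ is a body and $B\subset\R^k$ is a closed ball. Put $S=\varphi(X\times B)$. We claim that for $t\in\inte B$ the slice $F_t=\{x:(x,t)\in S\}$, which contains $A$, is a homological competitor of $(X,A)$.

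Let $\widehat B=B/\partial B\cong\Sp^k$. Then $\varphi$ descends to $D\times\widehat B$. Write $\widehat S$ for the image of $X\times\widehat B$, and $p:\widehat S\to\widehat B$ for the projection. Suppose that $a\in H^{d-1}(A;G)$ extends to $F_t$. It then extends to a neighborhood of $F_t$, and so gives a class $c$ on $p^{-1}(I)$ for a small ball $I$ around $t$. The class $c\star p$ on $\widehat S$ restricts to $a\times[\widehat B]$ on $A\times\widehat B$. Pulling back by $\varphi$, we find that $a\times[\widehat B]$ extends to $X\times\widehat B$. The splitting
\[
H^{d-1+k}(Z\times\widehat B;G)\cong H^{d-1+k}(Z;G)\oplus H^{d-1}(Z;G)
\]
is natural in $Z$, so $a$ extends to $X$. This proves the claim.

The sets $X$ and $S$ are rectifiable. By the coarea formula, Theorem~\ref{thm:main}, and the product formula \cite[3.2.22, 3.2.23]{Fed},
\[
\cH^{d+k}(S)\ge\int_B\cH^d(F_t)\,dt\ge|B|\,\cH^d(X)=\cH^{d+k}(X\times B).\qedhere
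\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MS}]
Let $F$ be a Mumford--Shah competitor of $E$ in a ball, and let $B$ be a slightly larger closed ball. Choose components $W_1,\dots,W_m$ of $\partial B\setminus E$ that exhaust it up to measure $\varepsilon$, and put $F'=F\cup(\partial B\setminus\bigcup_jW_j)$. Take a ball $D$ with $B\subset\inte D$, so large that any two $W_j$ in the same component of $\R^n\setminus E$ lie in the same component of $D\setminus E$.

Two points of $\partial D$ joined by a path in $D\setminus F'$ are also joined in $D\setminus E$. Indeed, if the path meets $B$, its first and last points in $B$ lie in $\bigcup_jW_j$. They are not separated by $F$, hence not by $E$, so they can be joined in $D\setminus E$.

Let $A=E\cap\partial D$. For compact $Z\subset D$ with $Z\cap\partial D=A$, Alexander duality identifies the coboundary $H^{n-2}(A;G)\to H^{n-1}(Z,A;G)$ with the map $\widetilde H_0(\partial D\setminus A;G)\to\widetilde H_0(D\setminus Z;G)$ induced by inclusion. Its kernel consists of the classes that extend to $Z$. We have shown that the kernel for $F'\cap D$ lies in the kernel for $E\cap D$. So $F'\cap D$ is a homological competitor, and Theorem~\ref{thm:main} gives $\cH^{n-1}(E\cap D)\le\cH^{n-1}(F\cap D)+\varepsilon$.
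\end{proof}

\section{Proof of Theorem~\ref{thm:cones}}

The links $L_2$ and $L_3$ do not minimize area, but they do once the distance to them is penalized quadratically. We begin with the one-dimensional version of this statement.

\begin{lemma}\label{lem:net}
Let $\cN$ be a finite simple graph embedded in a smooth Riemannian manifold $M$, with geodesic edges meeting in threes at $120^\circ$. Put $\delta=\dist(\cdot,\cN)$ and $M_\eta=\{\delta<\eta\}$. For each edge $e$ and small $\eta$, let $c_e\in H^1(M_\eta)$ be the class dual to a normal disk through the midpoint of $e$. There is $K$ such that, for all small $\eta$, every compact $S\subset M_\eta$ on which no $c_e$ vanishes satisfies
\[
\int_S(1+K\delta^2)\,d\cH^1\ge\cH^1(\cN).
\]
\end{lemma}

\begin{proof}
Prolong each edge $e$ slightly. Near it, let $\delta_e$ be the distance to the prolonged geodesic and $s_e$ the arclength parameter of the nearest point. Then
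\begin{equation}\label{eq:fermi}
\nabla s_e\perp\nabla\delta_e^2,\qquad|\nabla s_e|^2\le1+C\delta_e^2 .
\end{equation}

\emph{Three functions at a vertex.} Let $i=1,2,3$ label the edges at a vertex $o$, with $s_i(o)=0$ and $s_i$ increasing along the edge. Put $r=\dist(\cdot,o)$ and $s^\pm=\max(\pm s,0)$. The angle condition gives, near $o$,
\[
\Big|\sum_is_i\Big|\le C_1r^2,\qquad\sum_is_i^2\le\tfrac32r^2+O(r^3),\qquad\delta_i^2=r^2-s_i^2+O(r^3).
\]
Moreover $\delta_i\le C(\delta+s_i^-)$, since $\delta_i\le Cs_i^-$ on $\cN$ near $o$ and both functions are Lipschitz. Define
\[
f_i=s_i+\beta(s_i^-)^3-\alpha\,(1-s_i^+/\ell)\,\delta_i^2,\qquad\alpha=60C_1,
\]
where $\beta$ will be large and then $\ell$ small. We work where $r\le6\ell/5$ and all $s_i\le\ell$.

Where $s_i<0$, \eqref{eq:fermi} and $3\beta s_i^2\le1$ give
\[
|\nabla f_i|^2\le1-3\beta s_i^2+(C+4\alpha^2)\delta_i^2 .
\]
This is at most $1+C'\delta^2$ once $\beta$ is large, independently of $\ell$. Where $s_i>0$ we have $\delta_i\le C\delta$, so $|\nabla f_i|^2\le1+C(\ell)\delta^2$.

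At any point, the index with the smallest $|s_i|$ has $|s_i|\le3r/4$ and $\delta_i^2\ge r^2/3$. For this index, $(1-s_i^+/\ell)\delta_i^2\ge r^2/30$. Hence $\sum_if_i\le-C_1r^2+C\beta r^3$. Fixing $\ell$ small and then $K$ large, we obtain
\begin{equation}\label{eq:fi}
|\nabla f_i|\le1+K\delta^2,\qquad f_1+f_2+f_3\le0,\qquad f_i=\ell\text{ on }\{s_i=\ell\}.
\end{equation}

\emph{The comparison.} Let $\eta\ll\ell$, and assume $\cH^1(S)<\infty$. The normal disks at distance $\ell$ from the vertices cut $M_\eta$ into open tubes along the edges and relatively closed regions around the vertices. The set $S$ meets every normal disk of the tube along $e$, since otherwise $c_e|_S=0$. By \eqref{eq:fermi}, this tube contributes at least $\cH^1(e)-2\ell$ to the integral. It remains to show that each vertex region $W$ contributes at least $3\ell$.

Let $A_1,A_2,A_3$ be the disks bounding $W$. For each $i$, some component of $S\cap W$ joins $A_i$ to another $A_j$. Otherwise $S\cap W$ would have an open and closed subset $S'$ containing $S\cap A_i$ and missing the other two disks. Consider the function that increases from $0$ to $1$ along the $i$-th tube towards $A_i$, equals $1$ on $S'$, and vanishes on the rest of $S$. It would be a continuous real lift of a map $S\to\R/\Z$ representing $\pm c_i|_S$, a contradiction.

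If no component meets all three disks, then two different components each join two of them. The disks are at mutual distance nearly $\sqrt3\,\ell>3\ell/2$, so the contribution is at least $3\ell$. If one component meets all three, it is a continuum of finite length and hence arcwise connected. It then contains three arcs, possibly degenerate and disjoint except at a common endpoint $p$, joining $p$ to the $A_i$. By \eqref{eq:fi} they contribute at least $\sum_i(\ell-f_i(p))\ge3\ell$.
\end{proof}

Let $O\subset\Sp^5$ be an open neighborhood of $L\in\{L_2,L_3\}$. We say that a compact set $S\subset O$ \emph{detects} $L$ if every class in $H^2(O)$ that is nonzero on $L$ is nonzero on $S$. From now on, $\delta$ is the spherical distance to $L$.

\begin{lemma}\label{lem:links}
For $L\in\{L_2,L_3\}$ there are a neighborhood $O$ and a constant $K$ such that every compact rectifiable $S\subset O$ detecting $L$ satisfies
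\[
\int_S(1+K\delta^2)\,d\cH^2\ge\cH^2(L).
\]
\end{lemma}

\begin{proof}
For $L_2$, let $O$ be a thin tubular neighborhood, with nearest-point projection $\rho$. Since $L_2$ has zero mean curvature, the two-dimensional Jacobian of $\rho$ is at most $1+K\delta^2$. The generator of $H^2(L_2)$ vanishes on the complement of any point, so $\rho(S)=L_2$. The area formula gives the claim.

Now let $L=L_3$. It is invariant under $R_t(z,w)=(e^{it}z,e^{3it}w)$, whose generator $J=(iz,3iw)$ has no zeros on $\Sp^5$. Consider the graph
\[
\cN=\{(\cos s\,\omega,\ \sin s\,v_j):0\le s\le\tfrac\pi2,\ \omega^3=1,\ j=1,2,3\}.
\]
Its nine edges are orthogonal to $J$ and meet in threes at $120^\circ$. It is preserved by $R_{2\pi/3}$, and $L$ is the disjoint union of the sets $R_t\cN$, $0\le t<2\pi/3$.

\emph{A slicing function.} Take smooth functions $\chi_j$ on $\C P^1$, equal to $1$ near $[v_j]$ and to $0$ near the other two points $[v_i]$. Writing $w\cdot v_j$ for the complex bilinear product, set
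\[
\Theta(z,w)=\frac{z^3}{3|z|}+3|w|\sum_j\chi_j([w])\,w\cdot v_j .
\]
Each term is homogeneous of degree two in its variable and smooth away from the origin, so $\Theta$ is $C^{1,1}$. Also $\Theta\circ R_t=e^{3it}\Theta$. At points of $\cN$,
\[
\Theta=\tfrac13|J|^2,\qquad d\operatorname{Im}\Theta=\operatorname{Im}(\bar z\,dz)+3\operatorname{Im}(\bar w\cdot dw)=\langle J,\cdot\,\rangle .
\]
Let $\tau=\frac13\arg\Theta\in\R/\frac{2\pi}3\Z$ on $\Sp^5\cap\{\Theta\ne0\}$. Then $\tau\circ R_t=\tau+t$ and $\tau=0$ on $\cN$. The field $\nabla\tau-J/|J|^2$ is orthogonal to $J$, locally Lipschitz, and zero on $L$. Hence, near $L$,
\begin{equation}\label{eq:tau}
|J|\,|\nabla\tau|\le1+C\delta^2 .
\end{equation}

\emph{The slices.} The set $M=\{\tau=0\}$ is a $C^1$ hypersurface transverse to $J$. It maps by local $C^1$ diffeomorphisms to the local orbit spaces of the flow. We give it the smooth structure of these spaces, in which $h(v,v)=|J\wedge v|^2$ is a smooth metric. The $h$-length of a curve is the area it sweeps per unit time. Thus
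\[
\cH^2(L)=\tfrac{2\pi}3\,\cH^1_h(\cN),
\]
and the edges of $\cN$ are $h$-geodesics because the sheets are minimal \cite{HL}. Being orthogonal to $J$, they also meet at $120^\circ$ for $h$. So Lemma~\ref{lem:net} applies to $(M,h)$, with a constant $K_0$ and the distance function $\delta_h$.

Put $O=\bigcup_tR_tM_\eta$ with $\eta$ small, and extend $\delta_h$ to $O$ by invariance. If $p\in M$ and $R_tq$, with $q\in\cN$ and $|t|\le\pi/3$, is a nearest point of $L$, then $|t|\le C\delta(p)$ because $\tau$ is Lipschitz near $L$. Therefore $\delta_h\le C\delta$ on $O$.

Over a short interval $I$, the flow identifies $O\cap\tau^{-1}(I)$ with $M_\eta\times I$, so $c_e\star\tau\in H^2(O)$ is defined. On $L$ it restricts to some $\pm a_j$, which is nonzero by \eqref{eq:L3}. Hence it is nonzero on $S$. By \eqref{eq:slice}, no $c_e$ vanishes on $S_t=R_{-t}(S\cap\{\tau=t\})$, for any $t$. For $K$ large, \eqref{eq:tau}, the coarea formula and $h(v,v)\le|J|^2|v|^2$ now give
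\begin{align*}
\int_S(1+K\delta^2)\,d\cH^2&\ge\int_S(1+K_0\delta_h^2)\,|J|\,|\nabla\tau|\,d\cH^2\\
&\ge\int_0^{2\pi/3}\!\!\int_{S_t}(1+K_0\delta_h^2)\,d\cH^1_h\,dt\ \ge\ \cH^2(L).\qedhere
\end{align*}
\end{proof}

A spherical factor of large dimension supplies the penalization.

\begin{proposition}\label{prop:cone}
Let $q\in\{2,3\}$. For all large $N$, the cone
\[
E_q=\big\{(\sqrt{2/N}\,|y|\,\xi,\ y):\xi\in L_q,\ y\in\R^{N+1}\big\}\subset\R^6\times\R^{N+1}
\]
is Almgren minimal of dimension $d=N+3$.
\end{proposition}

\begin{proof}
Let $L=L_q$, and take $O,K$ from Lemma~\ref{lem:links}. Write $x=r\sin\theta\,\xi$ and $y=r\cos\theta\,\sigma$, with $\xi\in\Sp^5$ and $\sigma\in\Sp^N$. Away from its vertex, the cone is given by $\xi\in L$ and $\theta=\theta_0:=\arctan\sqrt{2/N}$. For $N\ge8$ we have $\theta_0\le1/2$ and $1\le N\theta_0^2\le2$.

The function $W(\theta)=\sin^2\theta\cos^N\theta$ has its maximum $W_0$ at $\theta_0$. Put $\lambda=\theta/\theta_0-1$. For $|\lambda|\le1/2$ we have $\sin\theta\ge\theta_0/4$, and
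\[
|(\log W)''|=\frac2{\sin^2\theta}+\frac N{\cos^2\theta}\le\frac{2C_0}{\theta_0^2}
\]
with an absolute constant $C_0$. Hence $W\ge W_0e^{-C_0\lambda^2}$ in this range. Fix $\Lambda\ge4\max(1,C_0,K)$ with $\{\delta^2\le1/\Lambda\}\subset O$, and let $N\ge128\Lambda$. Define
\[
u=\Lambda\big(\lambda^2+\delta(\xi)^2\big),\qquad\Phi=\frac{W_0}d\,r^d(1-u)^+ ,
\]
with $\Phi=0$ where $x=0$ or $y=0$. The function $\Phi$ is locally Lipschitz; below, $|\nabla\cdot|$ denotes the pointwise Lipschitz constant. On $\Omega=\{\Phi>0\}$ we have $\xi\in O$, $|\lambda|\le1/2$, and
\[
r^2|\nabla u|^2\le4\Lambda^2\Big(\frac{\lambda^2}{\theta_0^2}+\frac{\delta^2}{\sin^2\theta}\Big)\le64\Lambda Nu\le\frac{d^2u}2 .
\]
Consequently $|\nabla\Phi|^2\le W_0^2r^{2d-2}\big((1-u)^2+u/2\big)\le W_0^2r^{2d-2}e^{-u/2}$. By the choice of $\Lambda$,
\begin{equation}\label{eq:Phi}
|\nabla\Phi|\le W_0r^{d-1}e^{-C_0\lambda^2-K\delta^2}\le\frac{|x|^2|y|^N}{1+K\delta^2}\qquad\text{on }\Omega .
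\end{equation}
So the map $f=(\Phi,\sigma):\Omega\to(0,\infty)\times\Sp^N$ has coarea factor at most $|x|^2/(1+K\delta^2)$ on any rectifiable set.

Let $(X,A)=(E_q\cap\overline B_R,E_q\cap\partial B_R)$ and $Q=(0,W_0R^d/d)\times\Sp^N$. The map $(\xi,f)$ identifies $X\setminus(A\cup\{0\})$ with $L\times Q$. The K\"unneth formula and integration in polar coordinates give
\begin{equation}\label{eq:top}
H^d(X,A)\cong H^2(L),\qquad\cH^d(X)=|Q|\,\cH^2(L).
\end{equation}

Let $\varphi$ be a deformation in $\overline B_R$, and put $S=\varphi(X)$ and $S_v=S\cap f^{-1}(v)$ for $v\in Q$. We claim that the compact set $\xi(S_v)$ detects $L$. Let $c\in H^2(O)$ be nonzero on $L$. A small ball $I\subset Q$ around $v$ defines $\kappa=(\xi^*c)\star f\in H^d(\R^{d+4},A)$. Its restriction to $(X,A)$ corresponds to $c|_L\neq0$ under \eqref{eq:top}. Since $\varphi|_X$ is homotopic to the inclusion relative to $A$, the class $\kappa$ is nonzero on $(S,A)$. By \eqref{eq:slice}, $\xi^*c\ne0$ on $S_v$, which proves the claim.

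For almost every $v$ the slice $S_v$ is rectifiable. The map $\xi$ has pointwise Lipschitz constant $1/|x|$. The coarea formula and Lemma~\ref{lem:links} therefore yield
\begin{align*}
\cH^d(S)&\ge\int_Q\int_{S_v}\frac{1+K\delta^2}{|x|^2}\,d\cH^2\,dv\\
&\ge\int_Q\int_{\xi(S_v)}(1+K\delta^2)\,d\cH^2\,dv\ \ge\ |Q|\,\cH^2(L)=\cH^d(X).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
Take $N$ so large that $E_2$ and $E_3$ are both minimal. Let $B$ be the closed unit ball of $\R^{d+4}$, and let $(X_q,A_q)=(E_q\cap B,E_q\cap\partial B)$. The body $B\times B$ cuts from $E_2\times E_3$ the pair
\[
(X,A)=\big(X_2\times X_3,\ (A_2\times X_3)\cup(X_2\times A_3)\big).
\]
These are finite CW pairs. Cohomology in the top degree is a cokernel, so right exactness of the tensor product, \eqref{eq:top} and \eqref{eq:L3} give
\[
H^{2d}(X,A;G)\cong H^d(X_2,A_2)\otimes H^d(X_3,A_3)\otimes G\cong\Z_2\otimes(\Z_3\oplus\Z_3)\otimes G=0 .
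\]
Thus every class in $H^{2d-1}(A;G)$ extends to $X$, and $F=A$ is a homological competitor. But $\cH^{2d}(A)=0<\cH^{2d}(X)$. By Theorem~\ref{thm:main}, $E_2\times E_3$ is not Almgren minimal.
\end{proof}

\appendix
\section*{Appendix}

For $d=2$, the group $\pi_{d-1}(Y)$ in Proposition~\ref{prop:key} need not be abelian. A commutator indeed produces a counterexample.

\begin{theoremA}
There are an open solid ellipsoid $U\subset\R^3$ and a two-dimensional Almgren-minimal set $E$ in $U$ such that $E$ is not homologically minimal and $E\times\R$ is not Almgren minimal in $U\times\R$.
\end{theoremA}

We use the following case of \cite[Theorems 2 and 7]{DGM}. Let $\Gamma\subset\R^3$ be a smooth embedded closed curve, and let $K_0\subset\R^3\setminus\Gamma$ be bounded, relatively closed and rectifiable, with finite area. Let $m$ be the infimum of $\cH^2(\varphi(K_0))$ over Lipschitz maps $\varphi$ homotopic to the identity through maps sending $\Gamma$ into $\Gamma$. Along a subsequence of any minimizing sequence, the area measures converge in $\R^3\setminus\Gamma$. The support $E\subset\R^3\setminus\Gamma$ of the limit has area $m$, and no such map $\varphi$ decreases its area.

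\begin{proof}
\emph{The curve.} In the closed unit disk let $p=(-1/2,0)$ and $q=(0,0)$. Join $p$ to $(1,0)$ by a simple arc through the open upper half-disk. Lift this arc to the northern hemisphere of $\Sp^2$, and lift its mirror image in the first axis to the southern hemisphere. The two lifts form one arc. Let $\Gamma_1\subset\Sp^2$ be the smooth boundary of a thin neighborhood of it, chosen so that its vertical projection $\gamma$ is immersed with transverse double points.

The curve $\gamma$ follows a loop around $q$, circles $p$, retraces the loop, and circles $p$ in the opposite sense. So it represents a nontrivial commutator in $\pi_1(\R^2\setminus\{p,q\})$. Let $\Omega$ be the set of points about which $\gamma$ has nonzero winding number. Take disjoint disks around $p$ and $q$, both of area $\kappa$, that miss $\gamma$ and hence $\Omega$. Any null-homotopy of $\gamma$ covers $\Omega$ and at least one of these disks entirely.

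Let $U$ and $\Gamma$ be the images of the open unit ball and of $\Gamma_1$ under $(x',x_3)\mapsto(x',\lambda x_3)$. The curve $\Gamma$ is null-homologous over $\Z$ in
\[
\Sigma=(\gamma\times[-\lambda,\lambda])\cup(\overline\Omega\times\{0\}).
\]
Fix $\lambda>0$ so small that $\cH^2(\Sigma)<|\Omega|+\kappa$.

\emph{The minimal set.} Let $K_0$ be one of the two disks forming $\partial U\setminus\Gamma$. For every admissible $\varphi$, the curve $\Gamma$ is contractible in $\varphi(K_0)\cup\Gamma$. Projecting vertically gives $m\ge|\Omega|+\kappa$. By nearest-point projection, we may take the minimizing sequence in the convex hull of $\Gamma$. This hull lies in $U\cup\Gamma$ by strict convexity. The limit set $E\subset U$ is therefore Almgren minimal in $U$, the set $E\cup\Gamma$ is compact, and $\cH^2(E)>\cH^2(\Sigma)$.

\emph{A better homological competitor.} Put $\rho=\dist(\cdot,\Gamma)$ and $A_t=E\cap\{\rho=t\}$. By the coarea formula, there is a sequence $t\to0$ along which $A_t$ is rectifiable and $t\,\cH^1(A_t)\to0$. Let $C_t$ be the union of the segments from the points of $A_t$ to their nearest points on $\Gamma$, so that $\cH^2(C_t)\le Ct\,\cH^1(A_t)$. Set
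\[
F=\Sigma\cup C_t\cup(E\cap\{\rho\le t\}).
\]
Let $D$ be a body with $E\cap\{\rho\ge t\}$ in its interior, and let $(X,A)=(E\cap D,E\cap\partial D)$. Then $F$ is compact and rectifiable, $A\subset F$, and $\cH^2(F)<\cH^2(X)$ for small $t$ in the sequence.

Any $b\in H^1(F;G)$ vanishes on $\Gamma$, which bounds in $\Sigma$. Hence it vanishes on $A_t$, which is homotopic into $\Gamma$ within $F$. By Mayer--Vietoris, the restriction of $b$ to $X\cap\{\rho\le t\}$ and the zero class on $X\cap\{\rho\ge t\}$ come from one class on $X$. This class extends $b|_A$. So $F$ is a homological competitor, and $E$ is not homologically minimal.

\emph{The cylinder.} Let $I=[0,T]$, let $B\subset\R^3$ be a closed ball containing $X\cup F$, and put
\[
F'=(F\times I)\cup(B\times\partial I),\qquad A'=(A\times I)\cup(X\times\partial I).
\]
A class in $H^2(F';G)$ vanishes on $B\times\partial I$. It therefore comes from a class $b\times[I]$ in $H^2(F',B\times\partial I;G)\cong H^1(F;G)$. If $\tilde b\in H^1(X;G)$ extends $b|_A$, then $\tilde b\times[I]$ is a class on $X\times I$ with the same restriction to $A'$. Thus $F'$ is a homological competitor of $(X\times I,A')$. For large $T$,
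\[
\cH^3(F')=T\,\cH^2(F)+2|B|<T\,\cH^2(X)=\cH^3(X\times I).
\]
Theorem~\ref{thm:main} with $d=3$ shows that $E\times\R$ is not Almgren minimal.
\end{proof}

\end{document}
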